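\documentclass{amsart}
\usepackage{amssymb}
\newtheorem*{MainTheorem}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\nrm}[1]{\Vert#1\Vert}
\newcommand{\brk}[1]{\langle#1\rangle}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbf D}
\newcommand{\rd}{\partial}
\newcommand{\nb}{\nabla}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cW}{\mathcal W}
\newcommand{\sH}{\mathsf H}
\newcommand{\sm}{\mathsf m}
\newcommand{\sq}{\mathsf q}
\newcommand{\sz}{\mathsf z}
\newcommand{\Alow}{\underline A}
\newcommand{\curl}{\operatorname{curl}}
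\newcommand{\dv}{\operatorname{div}}
\newcommand{\pfstep}[1]{\par\vspace{0.08in}{\it #1.}}

\begin{document}

\title[Yang-Mills equations on rough space-times]{Global well-posedness of the Yang-Mills equations on rough space-times using the Yang-Mills heat flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Yang-Mills equations on a spatially compact $(1+3)$-dimensional space-time whose metric $g$ satisfies only $\rd g\in L^1_tL^\infty_x$, the standard hypothesis for the energy inequality. For arbitrary data of finite energy we prove global existence, unconditional uniqueness up to gauge, and continuous dependence. All Lipschitz metrics are covered. With H\"older in place of Lipschitz regularity, the theorem fails even for Maxwell's equations.

The gauge is Oh's caloric-temporal gauge, built from the Yang-Mills heat flow of an auxiliary smooth metric. On such backgrounds the Strichartz estimates lose derivatives. We recover the loss by a trilinear null form estimate, proved on cubes of side $\lambda^{-1/2}$ for waves of frequency $\lambda$.
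\end{abstract}
\maketitle

\section{Introduction}
How rough can a space-time be and still carry a global Yang-Mills evolution? On Minkowski space, large solutions are global by the work of Eardley-Moncrief \cite{EM} for regular data and of Klainerman-Machedon \cite{KM} for data of finite energy. Chru\'sciel-Shatah \cite{CS} extended the first result to smooth globally hyperbolic space-times. These proofs rest on a representation formula for the wave operator or on sharp space-time estimates, and neither is available for a metric with only one derivative. Maxwell's equations need much less, namely the energy inequality, which holds as soon as
\begin{equation}\label{eq:class}
\rd g\in L^1_tL^\infty_x .
\end{equation}
This is the regularity of many space-times of interest. Impulsive gravitational waves \cite{LR} have Lipschitz metrics, and the rough vacuum solutions of \cite{KR,ST2} satisfy $\rd g\in L^2_tL^\infty_x$.

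We show that the non-abelian equations need nothing more than \eqref{eq:class}. Our starting point is the idea of Oh \cite{O1,O2} to choose the gauge by running the Yang-Mills heat flow for a short time.

\subsection{The Yang-Mills equations on a rough space-time}
Let $\Sigma$ be a closed oriented smooth $3$-manifold and $I=[0,T]$, with $T<\infty$ arbitrary. We fix a smooth Riemannian metric $\gamma$ on $\Sigma$, with Levi-Civita connection $\nb$, and write $\rd=(\rd_t,\nb)$. Function spaces on $\Sigma$ are defined by $\gamma$. Greek indices run over $0,1,2,3$, with $x^0=t$. Latin indices run over $1,2,3$ and are raised with $\gamma$.

Let $G$ be a compact group of unitary matrices, with Lie algebra $\mathfrak g$ and bi-invariant inner product. A connection is a $\mathfrak g$-valued 1-form $A=A_0dt+A_x$ on $I\times\Sigma$. Its covariant derivative is $\D=\rd+[A,\cdot]$, and its curvature is $F_{\alpha\beta}=\rd_\alpha A_\beta-\rd_\beta A_\alpha+[A_\alpha,A_\beta]$. For a Lorentzian metric $g$, the \emph{Yang-Mills equations} are
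\begin{equation}\label{eq:YM}\tag{YM}
d_A*_gF=0 .
\end{equation}
They are invariant under the gauge transforms $U\cdot A=UAU^{-1}-dU\,U^{-1}$.

The restriction of $*_gF$ to a time slice is, up to sign, the \emph{electric displacement} $\cD$; see \S\ref{ss:system}. We regard it as a vector density. An initial data set consists of $\overline A=A_x(0)$ and $\overline\cD=\cD(0)$, subject to the \emph{constraint equation}
\begin{equation}\label{eq:constraint}
\rd_j\overline\cD^j+[\overline A_j,\overline\cD^j]=0 .
\end{equation}

\subsection{Statement of the Main Theorem}
\begin{definition}[Admissible metrics]
A continuous Lorentzian metric $g$ on $I\times\Sigma$ is \emph{admissible} if the slices $\{t\}\times\Sigma$ are spacelike and \eqref{eq:class} holds.
\end{definition}

\begin{definition}[Finite energy data and solutions]\label{def:sol}
A \emph{finite energy data set} is a pair $(\overline A,\overline\cD)\in H^1\times L^2$ satisfying \eqref{eq:constraint}. A \emph{finite energy solution} is a connection which solves \eqref{eq:YM} in distributions and satisfies
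\[
\nrm{A}_{\mathcal X}:=\nrm{A}_{L^\infty H^1}+\nrm{\rd_tA_x}_{L^\infty L^2}<\infty .
\]
We denote by $\mathcal G$ the group of $G$-valued maps $U\in L^\infty H^2$ with $\rd_tU\in L^\infty H^1$.
\end{definition}

The group $\mathcal G$ acts on finite energy solutions. For any such solution, $(A_x,\cD)$ is weakly continuous in $H^1\times L^2$, so its data are defined at every time.

\begin{MainTheorem}[Global well-posedness on rough space-times]
Let $g$ be admissible, and let $(\overline A,\overline\cD)$ be a finite energy data set.
\begin{enumerate}
\item There is a finite energy solution $A$ on $I\times\Sigma$ with these data. It satisfies $(A_x,F)\in C(I;H^1\times L^2)$ and $\nrm{F(t)}_{L^2}\le C_g\nrm{F(0)}_{L^2}$.
\item Every finite energy solution with these data equals $U\cdot A$ for some $U\in\mathcal G$ with $U(0)=\mathrm{Id}$.
\item Let $g_n\to g$ uniformly, with $g_n$ admissible and $\rd g_n$ bounded in $L^1L^\infty$. Let $A^n$ be finite energy solutions for $g_n$ whose data converge to $(\overline A,\overline\cD)$ in $H^1\times L^2$. Then every subsequence has a further subsequence along which, after gauge transforms, $A^n\to A$ weakly-$*$ in $L^\infty H^1$. If $g_n=g$, then also $(A^n_x,F^n)\to(A_x,F)$ in $C(I;H^1\times L^2)$.
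\end{enumerate}
\end{MainTheorem}

Lipschitz regularity cannot be lowered to $C^\alpha$ for any $\alpha<1$, even when $G=\mathrm U(1)$. Indeed, on $I\times\mathbb T^3$ take
\[
g=-dt^2+a(t)^{-1}(dx^1)^2+(dx^2)^2+a(t)(dx^3)^2,\qquad A=i\phi(t,x^1)\,dx^2 .
\]
Then \eqref{eq:YM} reads $\rd_t^2\phi=a(t)\rd_1^2\phi$. Colombini-De Giorgi-Spagnolo \cite{CDS} constructed positive $a\in C^\alpha$ for which this equation has no energy estimate.

The closest earlier result is that of Chru\'sciel-Shatah \cite{CS}, which concerns smooth metrics and data in $H^2\times H^1$ or better; see also Ghanem \cite{Gh}. At finite energy, Nicolas-Taujanskas \cite{NT} treated the Maxwell-scalar field system on the Einstein cylinder, by conformal patching from Minkowski space. Unconditional uniqueness at finite energy for Maxwell-Klein-Gordon on Minkowski space is due to Masmoudi-Nakanishi \cite{MN}. We know of no published global result for large Yang-Mills fields on a general Lipschitz metric, however smooth the data.

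There are two obstacles. The first is that solutions cannot be expected to be smooth, so the problem has to be solved at the energy level. The second is that the finite energy theory \cite{KM,O1} already sits at the forbidden endpoint $L^2_tL^\infty_x$ of the Strichartz estimates. For Lipschitz metrics these estimates lose a further $1/6$ of a derivative \cite{T1}, and the loss is real \cite{ST1}. The bilinear null form estimates of Tataru \cite{T2} require two derivatives of the metric. We shall use a \emph{trilinear} estimate instead, in which the null structure gains $1/4$ of a derivative.

We treat only closed $\Sigma$ and the trivial bundle, which is the only bundle when $G$ is connected and simply connected. We make no claim about higher regularity.

\subsection{The Yang-Mills heat flow}\label{ss:heat}
Following \cite{O1}, we extend a smooth connection on $I\times\Sigma$ to $s\ge0$ by the \emph{dynamic Yang-Mills heat flow}
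\begin{equation}\label{eq:HF}\tag{dYMHF}
\rd_sA_\alpha=\D^jF_{j\alpha},\qquad\alpha=0,1,2,3 .
\end{equation}
The flow commutes with gauge transforms $U(t,x)$. Given $s_0>0$, an underline denotes evaluation at $s=s_0$. The connection is in the \emph{caloric-temporal gauge} if $\Alow_0=0$. This gauge was introduced in \cite{O1}, as a short time relative of Tao's caloric gauge for wave maps \cite{Tao}.

Our flow is that of the smooth metric $\gamma$, which has nothing to do with $g$. Consequently the parabolic theory never sees the rough metric.

\subsection{Overview of the arguments}
\pfstep{1. The gauge}
In the caloric-temporal gauge we have $A=\Gamma F+\cR$. Here $\Gamma$ is a fixed linear operator of order $-1$, and $\cR$ is smoother than $A$ by almost half a derivative. The same holds for differences. This gives compactness, and hence existence. The real task is uniqueness, for which we estimate the difference of two curvatures in a space of negative order.

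\pfstep{2. Strichartz estimates with loss}
Consider an interaction of three waves of frequency $\lambda$. Estimated by Bernstein's inequality, it is too large by a factor $\lambda^{1/2}$. Strichartz estimates on short time intervals, used twice, reduce this factor to $\lambda^{0.21}$. Such use of frequency dependent time intervals goes back to \cite{BC,T1}, and to \cite{KT} in combination with the energy method.

\pfstep{3. The null structure}
The trilinear terms in the energy estimate vanish on parallel plane waves. This does not require the gauge to be adapted to $g$. It is enough that $\Gamma F$ is, to leading order, the contraction of $F$ with \emph{some} vector.

\pfstep{4. Freezing the metric}
On cubes of side $\lambda^{-1/2}$ the metric can be frozen, at the price of an error of size $\lambda^{1/2}$ in the equation. Waves at angle $\theta$ are off resonance by $\lambda\theta^2$. An integration by parts in time, as in the normal form method \cite{Sh}, therefore reduces matters to $\theta\lesssim\lambda^{-1/4}$. There the null structure gains $\lambda^{-1/4}$, which beats $\lambda^{0.21}$.

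\subsection{Outline of the paper}
Sections \ref{s:not} and \ref{s:prelim} contain notation and preliminaries. In Section \ref{s:red} we reduce the Main Theorem to Theorems \ref{thm:gauge} and \ref{thm:uniq}. The first is proved in Section \ref{s:gauge}. Section \ref{s:waves} contains the Strichartz and trilinear estimates, and Section \ref{s:uniq} deduces the second theorem from them. Appendix \ref{s:app} deals with the approximation of data.

\section{Notations and Conventions}\label{s:not}
\subsection{Schematic notations}
We write $\cO(\phi_1,\dots,\phi_k)$ for a pointwise multilinear expression with smooth coefficients. Primes refer to a second connection and $\delta$ to differences, as in $\delta F=F-F'$. The norm of $L^p_x$ is $\nrm{\cdot}_p$, and $L^pL^q=L^p_tL^q_x$. We fix
\[
\kappa=9/20 .
\]

\subsection{Frequency decompositions}
On $\R^3$, the $P_\nu$ with $\nu\in\{1,2,4,\dots\}$ are inhomogeneous Littlewood-Paley projections. We write $f_\nu=P_\nu f$, and $\widetilde P_\nu$ for a fattened projection. A function \emph{has frequency $\nu$} if its spatial Fourier transform is supported where $\brk\xi\sim\nu$. We put $\nrm f_{\cB^\sigma}=\sup_\nu\nu^\sigma\nrm{f_\nu}_2$, and define $\cB^\sigma(\Sigma)$ by a partition of unity.

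\subsection{Operators on $\Sigma$}
Let $\sH=1+\nb^*\nb$, acting on tensors on $\Sigma$. Viewing $F$ as the pair of tensors $(F_{jk},F_{j0})$, we set
\[
(\Gamma F)_\alpha=-\nb^j(\sH^{-1}F)_{j\alpha},\qquad\cR=A-\Gamma F .
\]
Thus $\Gamma$ is a pseudodifferential operator of order $-1$. Its principal symbol is $F\mapsto-i|\xi|_\gamma^{-2}\xi^jF_{j\alpha}$.

\section{Preliminaries}\label{s:prelim}
\subsection{The equations as a symmetric hyperbolic system}\label{ss:system}
As $g$ is continuous, there is a smooth timelike vector field $X$ with $Xt=1$. After pulling back by its flow, which does not affect our definitions, we may assume that $\rd_t$ is timelike. Thus
\[
g=-N^2dt^2+h_{jk}(dx^j+\beta^jdt)(dx^k+\beta^kdt),\qquad|\beta|_h<N .
\]
In oriented coordinates, put $E_j=F_{j0}$ and $F_{jk}=\epsilon_{jkl}B^l$. The corresponding components $\cH,\cD$ of $*_gF$ are determined by
\[
E=\sm\cD+\beta\times B,\qquad\cH=\sm B-\beta\times\cD,\qquad\sm=Nh/\sqrt{\det h}.
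\]
Let $u=(\cD,B)$, $V=(E,\cH)$ and $J(a,b)=(-b,a)$. Then \eqref{eq:YM} and the Bianchi identity become
\begin{equation}\label{eq:sys}
\rd_tu+J\curl V=-\cQ(A,(u,V)),\qquad\dv u=-[A_j,u^j],\qquad V=Mu,
\end{equation}
where
\[
\cQ(b,(u,V))=[b_0,u]+J[b_x\times V],\qquad M=\sm-J\beta\times{}.
\]
Note that $F$ is a constant linear function of $Z=(u,V)$. We denote it by $F[Z]$.

The matrix $M$ lies in the convex set $\mathbb M$ of positive definite symmetric $6\times6$ matrices commuting with $J$. Conversely, every element of $\mathbb M$ has the above form, for the metric with $N=1$ and $h=\sm/\det\sm$. We may therefore work with $M$ in place of $g$. We set
\[
\ell(t)=1+\nrm{\rd M(t)}_\infty\in L^1(I).
\]
For smooth solutions, the energy $\mathbf E=\frac12\int\brk{Mu,u}$ obeys
\begin{equation}\label{eq:energy}
\mathbf E'(t)=\tfrac12\int\brk{\rd_tM\,u,u}.
\end{equation}
We also record an identity for $\xi,v\in\R^3$:
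\begin{equation}\label{eq:alg}
\xi\times\sm(\xi\times\sm v)=(\xi\cdot v)\,\sq\xi-(\xi\cdot\sq\xi)\,v,\qquad\sq:=(\det\sm)\sm^{-1}=N^2h^{-1}.
\end{equation}
It follows from $\sm a\times\sm b=\sq(a\times b)$.

\subsection{Products}
We use the standard product estimate
\begin{equation}\label{eq:prod}
\cB^{\sigma_1}\cdot\cB^{\sigma_2}\subset\cB^{\sigma_1+\sigma_2-3/2}\qquad(\sigma_1,\sigma_2<\tfrac32,\ \ \sigma_1+\sigma_2>0).
\end{equation}
For multiplication by $M$ on $\R^3$, we use the paraproduct $T_Mz=\sum_\nu M_{\le\nu/8}\,z_\nu$.

\begin{lemma}\label{lem:para}
Let $\nrm M_\infty\lesssim1$ and $\nrm{\nb M}_\infty\le\ell$, where $\ell\ge1$. Let $z\in L^2$. Suppose either that $k=0$ and $\nrm z_2\lesssim1$, or that $k=\kappa$ and $\nrm z_{\cB^{-\kappa}}\lesssim1$. Then for $\kappa\le\vartheta\le1$,
\begin{gather}
\nrm{P_\nu T_Mz}_2\lesssim\nu^k,\qquad\nrm{P_\nu T_Mz-Mz_\nu}_2\lesssim\nu^k\min(1,\ell/\nu),\label{eq:para1}\\
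\nrm{Mz-T_Mz}_{\cB^{\vartheta-k}}\lesssim\ell^\vartheta .\label{eq:para2}
\end{gather}
In particular $\nrm{Mz}_{\cB^{-k}}\lesssim\ell^\kappa$.
\end{lemma}
\begin{proof}
The first bound is clear. The operator $[P_\nu,M]$ has norm $O(\min(1,\ell/\nu))$ on $L^2$, and $\nrm{M_{>\nu/8}}_\infty\lesssim\min(1,\ell/\nu)$. This gives the second bound. Finally, $Mz-T_Mz=\sum_{\nu'}M_{>\nu'/8}z_{\nu'}$. When $P_\nu$ is applied, the terms $\nu'\ll\nu$ involve only frequencies $\sim\nu$ of $M$, and they contribute $\nu^k\min(1,\ell/\nu)$ in total. The others contribute
\[
\sum_{\nu'\gtrsim\nu}(\nu')^k\min(1,\ell/\nu')\lesssim\nu^k(\ell/\nu)^\vartheta .\qedhere
\]
\end{proof}

\subsection{Results from the literature}
We rely on the following three results.

\begin{theorem}[Chru\'sciel-Shatah \cite{CS}]\label{thm:CS}
If $g$ is smooth and admissible, every smooth data set satisfying \eqref{eq:constraint} has a smooth solution of \eqref{eq:YM} on $I\times\Sigma$.
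\end{theorem}

\begin{theorem}[Tataru \cite{T1}]\label{thm:T}
Let $P=g^{\alpha\beta}\rd_\alpha\rd_\beta$ on $I'\times\R^3$, where $g$ is uniformly Lorentzian with uniformly spacelike slices. Suppose that $\nrm{\rd g}_{L^1L^\infty}+|I'|\,\nrm{\rd^2g}_{L^1L^\infty}\lesssim1$. Then for $\frac1p+\frac1r=\frac12$, $2\le r<\infty$ and $t_0\in I'$,
\[
\nrm{|\nb|^{2/r}\phi}_{L^pL^r}+\nrm{\rd\phi}_{L^\infty L^2}\lesssim\nrm{\rd\phi(t_0)}_2+\nrm{P\phi}_{L^1L^2}.
\]
\end{theorem}

This is the theorem of \cite{T1} for $\rd^2g\in L^1L^\infty$, rescaled and combined with the energy inequality.

\begin{theorem}[Yang-Mills heat flow]\label{thm:HF}\leavevmode
\begin{enumerate}
\item For smooth data, \eqref{eq:HF} has a unique smooth solution for all $s\ge0$.
\item Let $\nrm{\overline A}_{H^1}\le K$. The DeTurck flow $\rd_sA^\sharp_j=\D^kF^\sharp_{kj}+\D_j\nb^kA^\sharp_k$ with data $\overline A$ has a solution in $C([0,s_*];H^1)$, where $s_*=s_*(K)>0$. It is smooth for $s>0$, and $\nrm{A^\sharp(s)}_{H^{1+k}}\le C_{K,k}s^{-k/2}$. For smooth $\overline A$, each $A^\sharp(s)$ is a smooth gauge transform of the solution in (1).
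\end{enumerate}
\end{theorem}

The spatial part of (1) is R\aa de's theorem \cite{R}, and the equation for $A_0$ is then linear parabolic. Part (2) is the usual contraction argument for a subcritical semilinear heat equation; compare \cite[Section 5]{O1}. DeTurck's trick also gives the smooth dependence on $t$ in (1).

\section{Reduction of the Main Theorem to Theorems \ref{thm:gauge} and \ref{thm:uniq}}\label{s:red}
\subsection{Preliminary results}
The following lemma is proved in Appendix \ref{s:app}.

\begin{lemma}[Approximation lemma]\label{lem:approx}
Every finite energy data set is the limit in $H^1\times L^2$ of smooth data sets satisfying \eqref{eq:constraint}.
\end{lemma}

If $\widetilde A=U\cdot A$, then
\begin{equation}\label{eq:U}
dU=UA-\widetilde AU .
\end{equation}
Hence bounds for $A_x$ and $\widetilde A_x$ in $H^1$ give a bound for $U$ in $H^2$ at the same time. Likewise, bounds for $A$ and $\widetilde A$ in $\mathcal X$ give a bound for $U$ in $\mathcal G$. Bounded sequences in $\mathcal G$ have uniformly convergent subsequences.

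\subsection{Reduction of the Main Theorem}
The first of our two theorems involves neither $g$ nor \eqref{eq:YM}.

\begin{theorem}[Estimates in the caloric-temporal gauge]\label{thm:gauge}
Let $K\ge1$. To each smooth connection on $I\times\Sigma$ with
\[
\nrm{A_x(0)}_{H^1}+\nrm F_{L^\infty L^2}\le K
\]
one can associate a smooth gauge transform $U$, with $U(0)$ depending only on $K$ and $A_x(0)$, so that the following hold after $A$ is replaced by $U\cdot A$.
\begin{enumerate}
\item We have
\begin{equation}\label{eq:g1}
\nrm A_{\mathcal X}+\nrm F_{L^\infty L^2}+\nrm\cR_{L^\infty H^{1+\kappa}}\le K_1,
\end{equation}
where $K_1$ depends only on $K$ and an upper bound for $T$.
\item There is $T_K>0$ with the following property. If $T\le T_K$, and $A,A'$ are two such connections with $A_x(0)=A_x'(0)$, then
\begin{equation}\label{eq:g2}
\nrm{\delta\cR(t)}_{H^1}\le K_1\Big(\nrm{\delta F(t)}_{\cB^{-\kappa}}+\int_0^t\nrm{\delta F}_{\cB^{-\kappa}}\,dt'\Big).
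\end{equation}
\end{enumerate}
\end{theorem}

\begin{theorem}[Uniqueness in the caloric-temporal gauge]\label{thm:uniq}
Let $g$ be admissible and $K_1\ge1$. There is $\epsilon>0$, depending only on $g$ and $K_1$, with the following property. Let $A,A'$ be finite energy solutions with the same data on a subinterval of $I$, which we translate to $[0,T']$. Suppose that both obey \eqref{eq:g1}, and that \eqref{eq:g2} holds for a.e.\ $t$. If $\int_0^{T'}\ell\le\epsilon$, then $A=A'$.
\end{theorem}

\begin{proof}[Proof of the Main Theorem]
\pfstep{Step 1: Uniqueness}
Let $A,A'$ be finite energy solutions with the same data. Extend both to $t<0$ by $A_x=\overline A$ and $A_0=0$. Mollify in $t$ with a kernel that sees only the past, and apply $e^{-\sH/n}$. We obtain smooth connections $A^n,A'^n$ which are bounded in $\mathcal X$ and have equal spatial parts at $t=0$. Their curvatures converge to $F,F'$ in $L^2L^2$.

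Apply Theorem \ref{thm:gauge} on a short interval $[0,T']$. By \eqref{eq:U}, the gauge transforms converge uniformly along a subsequence to $U,U'\in\mathcal G$, and $U(0)=U'(0)$. The transformed curvatures converge in $L^2L^2$, so the right side of \eqref{eq:g2} converges in $L^2_t$. By weak lower semicontinuity, $U\cdot A$ and $U'\cdot A'$ obey \eqref{eq:g1} and \eqref{eq:g2}. By Theorem \ref{thm:uniq} they coincide if $T'$ is small.

Now suppose that $A'=U\cdot A$ on $[0,t_0]$. Extend $U$ to later times by $U(t_0)$, and repeat the argument from $t_0$. By \eqref{eq:U}, $U(t_0)$ is bounded in $H^2$ in terms of $\nrm A_{\mathcal X}$ and $\nrm{A'}_{\mathcal X}$. The steps therefore have a uniform length, and (2) follows.

\pfstep{Step 2: Compactness and existence}
Let $A^n$ be finite energy solutions for coefficients $M_n\to M$, the convergence being uniform. Suppose that they obey \eqref{eq:g1} uniformly. By \eqref{eq:sys}, $\rd_tu^n$ is bounded in $L^\infty H^{-1}$. Along a subsequence we thus have
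\[
A^n\rightharpoonup A\ \text{ in }L^\infty H^1,\qquad A_x^n\to A_x\ \text{ in }C_tL^4,\qquad u^n\to u\ \text{ in }C_tH^{-1},
\]
and $u^n(t_n)\rightharpoonup u(t)$ in $L^2$ whenever $t_n\to t$. This suffices to pass to the limit in every product in $F$ and in \eqref{eq:sys}. Hence $A$ is a finite energy solution obeying \eqref{eq:g1}.

Suppose that the data of $A^n$ are gauge transforms of a convergent sequence of data. By \eqref{eq:U} these transforms are bounded in $H^2$. The data of $A$ are then a gauge transform of the limiting data, and we can undo it by a time independent gauge transform.

Now let $M_n$ be mollifications of $M$, and take smooth data from Lemma \ref{lem:approx}. Theorem \ref{thm:CS} gives smooth solutions, and \eqref{eq:energy} bounds their curvatures in $L^\infty L^2$. After applying Theorem \ref{thm:gauge}(1), we obtain a solution with the prescribed data.

\pfstep{Step 3: The energy identity}
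Passing to a subsequence, we may assume that $\rd_tM_n\to\rd_tM$ a.e., and that $\pm\rd_tM_n\le\ell_*M_n$ for a fixed $\ell_*\in L^1(I)$. Put $\chi(t)=\exp(-\int_0^t\ell_*)$. For the smooth solutions, with $M_n$ in place of $M$, \eqref{eq:energy} is equivalent to equality in
\begin{equation}\label{eq:wenergy}
\chi(t)\mathbf E(t)+\tfrac12\int_0^t\!\!\int\chi\brk{(\ell_*M-\rd_tM)u,u}\le\mathbf E(0).
\end{equation}
Both terms on the left are weakly lower semicontinuous, so the limit satisfies \eqref{eq:wenergy}.

By uniqueness, we may start from any time and in either direction. It follows that $\mathbf E$ is absolutely continuous, and that both inequalities in \eqref{eq:energy} hold a.e. So \eqref{eq:energy} holds, and weak continuity improves to $u,F\in C_tL^2$. In the gauge of \eqref{eq:g1}, we then have $\cR_x\in C_tL^2\cap L^\infty H^{1+\kappa}$. Hence $A_x\in C_tH^1$, which proves (1).

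\pfstep{Step 4: Continuous dependence}
By Steps 1 and 2, the solutions in (3) have gauge transforms which obey \eqref{eq:g1} uniformly. Step 2 and uniqueness give the weak convergence. Suppose that $g_n=g$. Then equality holds in \eqref{eq:wenergy} for each $A^n$ and for $A$, and the right sides converge. By lower semicontinuity, $\mathbf E^n(t_n)\to\mathbf E(t)$ whenever $t_n\to t$. Therefore $F^n\to F$ in $C_tL^2$. Since $\cR_x^n\to\cR_x$ in $C_tH^1$ by interpolation, the proof is complete.
\end{proof}

\section{Proof of Theorem \ref{thm:gauge}: Estimates in the caloric-temporal gauge}\label{s:gauge}
Extend $A$ by \eqref{eq:HF}. Let $s_0\le1$ be small depending on $K$, and let $0<s\le s_0$. In this section, implicit constants depend only on $K$ and an upper bound for $T/\sqrt{s_0}$.

\pfstep{Step 1: Covariant estimates}
Here $\D$ denotes the spatial covariant derivative. The Bianchi identity and commutation give
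\begin{equation}\label{eq:covheat}
(\rd_s-\D^j\D_j)\D^{(k)}F=\sum_{i+j=k}\cO(\D^{(i)}F,\D^{(j)}F)+\sum_{j\le k}\cO(\D^{(j)}F).
\end{equation}
At fixed $t$, put
\[
Y=\sum_{k\le5}\frac{s^k}{k!}\nrm{\D^{(k)}F}_2^2,\qquad Y_1=\sum_{k\le5}\frac{s^k}{k!}\nrm{\D^{(k+1)}F}_2^2 .
\]
By Kato's and Sobolev's inequalities, $\nrm\phi_6\le C(\nrm{\D\phi}_2+\nrm\phi_2)$. Estimating the cubic terms in $L^3\times L^6\times L^2$, we find
\[
Y'+Y_1\le CY^{3/4}(Y+Y_1)^{3/4}+CY .
\]
Hence $Y'\le C(Y+Y^3)$, and so $Y\lesssim1$ if $s_0$ is small. The Gagliardo-Nirenberg inequality for $|\D^{(k)}F|$ then gives
\begin{equation}\label{eq:cov}
\nrm{\D^{(k)}F}_2+s^{3/4}\nrm{\D^{(k)}F}_\infty\lesssim s^{-k/2}\qquad(k\le3).
\end{equation}

\pfstep{Step 2: Choice of the gauge}
Let $A^\sharp$ be the DeTurck flow of $A_x(0)$. Choose $U(0)$ so that $U(0)\cdot\Alow_x(0)=A^\sharp(s_0)$, and solve $\rd_tU=U\Alow_0$. After this gauge transform,
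\begin{equation}\label{eq:ct}
\Alow_0=0,\qquad\rd_t\Alow_j=\underline F_{0j},\qquad\Alow_x(0)=A^\sharp(s_0).
\end{equation}
We claim that for $k\le2$,
\begin{equation}\label{eq:ord}
s^{1/4}\nrm{\nb^{(k)}A}_\infty+\nrm{\nb^{(k)}F}_2+s^{3/4}\nrm{\nb^{(k)}F}_\infty\lesssim s^{-k/2}.
\end{equation}
We argue by induction on $k$. Converting $\nb^{(k)}$ into covariant derivatives involves at most $k-1$ derivatives of $A$. So \eqref{eq:cov} gives the bounds for $\nb^{(k)}F$, and also $\nrm{\nb^{(k)}\D F}_\infty\lesssim s^{-5/4-k/2}$. The bound for $\nb^{(k)}A$ holds at $(t,s)=(0,s_0)$ by Theorem \ref{thm:HF}(2). It extends to all $t$ by integrating \eqref{eq:ct}, and then to all $s$ by integrating \eqref{eq:HF}. This proves the claim. The same integration in $t$ gives $\nrm\Alow_{H^{1+k}}\lesssim s_0^{-k/2}$ for $k=0,1$.

\pfstep{Step 3: Proof of (1)}
Expanding \eqref{eq:covheat}, we have $(\rd_s+\sH)F=\mathcal F$, where
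\[
\mathcal F=\cO(A,\nb F)+\cO(\nb A,F)+\cO(A,A,F)+\cO(F,F)+\cO(F).
\]
By the definition of $\Gamma$, the linear terms cancel in the equation for $\cR(s)=A(s)-\Gamma F(s)$:
\begin{equation}\label{eq:R}
\rd_s\cR_\alpha=[A^j,F_{j\alpha}]-(\Gamma\mathcal F)_\alpha .
\end{equation}
By \eqref{eq:ord}, $\nrm{\rd_s\cR}_{H^{1+k}}\lesssim s^{-3/4-k/2}$ for $k=0,1$. By interpolation this holds for $k=\kappa$. As $\frac34+\frac\kappa2<1$, we may integrate from $s_0$ to $0$, obtaining $\nrm{\cR(0)}_{H^{1+\kappa}}\lesssim s_0^{-\kappa/2}$. Since $A=\Gamma F+\cR$ and $\rd_tA_j=F_{0j}+\D_jA_0$, \eqref{eq:g1} follows.

\pfstep{Step 4: Proof of (2)}
Let $T\le T_K:=\sqrt{s_0}$, so that the constants above do not depend on $s_0$. At fixed $t$, set
\[
\mathbf d=\sup_{0<s\le s_0}s^{\kappa/2}\big(\nrm{\delta A}_{H^1}+\nrm{\delta F}_2+s^{1/2}\nrm{\delta F}_{H^1}\big)<\infty .
\]
We claim that
\[
\nrm{\delta\mathcal F}_2+\nrm{\delta[A^j,F_{j\alpha}]}_{H^1}\lesssim s^{-3/4-\kappa/2}\,\mathbf d .
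\]
Indeed, put the factor carrying $\delta$ in $L^2$ and the others in $L^\infty$, and use \eqref{eq:ord}. The only exception is an undifferentiated $\delta A$. We put it in $L^6$, and use $\nrm{\nb^{(k)}F}_3\lesssim s^{-1/4-k/2}$.

Let $f=\nrm{\delta F(t,s=0)}_{\cB^{-\kappa}}$. For $k=0,1$, the operator $e^{-s\sH}$ maps $\cB^{-\kappa}$ to $H^k$ with norm $O(s^{-(k+\kappa)/2})$. Duhamel's formula and \eqref{eq:R} therefore give
\begin{align}
\nrm{\delta F(s)}_{H^k}&\lesssim s^{-(k+\kappa)/2}(f+s_0^{1/4}\mathbf d)\qquad(k=0,1),\notag\\
\nrm{\delta\cR(s)}_{H^1}&\lesssim\nrm{\delta\Alow}_{H^1}+s_0^{-\kappa/2}(f+s_0^{1/4}\mathbf d).\label{eq:dR}
\end{align}
Since $\delta A=\Gamma\delta F+\delta\cR$, these imply $\mathbf d\lesssim f+\nrm{\delta\Alow}_{H^1}+s_0^{1/4}\mathbf d$. We now fix $s_0=s_0(K)$ so small that the last term is absorbed.

By \eqref{eq:ct}, we have $\delta\Alow(0)=0$ and
\[
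\nrm{\rd_t\delta\Alow}_{H^1}\le\nrm{\delta\underline F}_{H^1}\le C_K(f+\nrm{\delta\Alow}_{H^1}).
\]
Gronwall's inequality and \eqref{eq:dR} at $s=0$ give \eqref{eq:g2}. \qed

\section{Estimates for Maxwell waves on a rough background}\label{s:waves}
In this section $M$ is defined on $\R^{1+3}$, with values in a compact convex subset of $\mathbb M$. We assume that $\nrm{\rd M(t)}_\infty\le\ell(t)$ with $\ell\in L^1(\R)$, and that $\ell\ge1$ on an interval $I$ of length at most $1$. Norms are taken over $I\times\R^3$. Constants depend on the compact set and on $\nrm\ell_{L^1}$.

\subsection{The spaces $\cW_\nu^q$}
For an $\R^{12}$-valued function $Z=(u,V)$ of frequency $\nu$, define
\begin{align*}
\cL_\nu Z&=\big(\rd_tu+J\curl V,\ \dv u,\ \nu(V-Mu)\big),\\
\nrm Z_{\cW^q_\nu}&=\nrm Z_{L^\infty L^2}+\nu^{-q}\nrm{\cL_\nu Z}_{L^1L^2}.
\end{align*}
We abbreviate $\cW_\nu=\cW_\nu^{2/5}$.

\begin{lemma}\label{lem:inv}
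Let $S$ be a scalar pseudodifferential operator of order $0$ in $x$, with smooth time independent symbol. Then $P_\nu S\widetilde P_\nu$ is bounded on $\cW^q_\nu$ and on $L^\infty_x$, uniformly in $\nu$. Translation by $y\in\R^3$ has norm $O(1+\nu|y|)$ on $\cW^q_\nu$.
\end{lemma}
\begin{proof}
The kernel of $S_\nu=P_\nu S\widetilde P_\nu$ is $O(\nu^3\brk{\nu(x-x')}^{-5})$. Hence $\nu[S_\nu,M]$ has norm $O(\ell(t))$ on $L^2$. The operator $[\nb,S_\nu]$ is bounded on $L^2$. Finally, $|M(t,x+y)-M(t,x)|\le\ell(t)|y|$.
\end{proof}

\subsection{Strichartz estimates with loss}
\begin{proposition}\label{prop:str}
For $\frac13\le q\le\frac12$, we have $\nrm Z_{L^2L^\infty}\lesssim\nu^{1.01+q/2}\nrm Z_{\cW^q_\nu}$.
\end{proposition}
\begin{proof}
Assume that $\nrm Z_{\cW_\nu^q}=1$ and that $\nu$ is large. Mollify $M$ in $(t,x)$ at scale $\rho=\nu^{q-1}$, using a nonnegative Schwartz kernel with compact Fourier support. The result $\widetilde M=\sm-J\beta\times{}$ has frequencies $\ll\nu$, and
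\[
\rho^{-1}\nrm{M-\widetilde M}_\infty+\nrm{\rd\widetilde M}_\infty+\rho\nrm{\rd^2\widetilde M}_\infty\lesssim\widetilde\ell(t),
\]
where $\widetilde\ell=\ell+\ell*\rho^{-1}\brk{t/\rho}^{-2}$. Also $|\rd\widetilde M|\lesssim\rho^{-1}$. Put
\[
\sigma(t)=\nu^q\widetilde\ell(t)+\nrm{\cL_\nu Z(t)}_2,\qquad\text{so that}\quad\nrm\sigma_{L^1(I)}\lesssim\nu^q .
\]
The function $V-\widetilde Mu$ has frequency $\nu$ and $L^2_x$ norm $O(\min(1,\sigma/\nu))$. By Bernstein's inequality, its $L^2L^\infty$ norm is $O(\nu^{3/2}\nu^{(q-1)/2})$, which is acceptable. It remains to estimate $u$.

Let $X=\rd_t-\beta\cdot\nb$ and $v=-J\curl(\sm u)$. Expanding $\curl(\beta\times u)$, and then using \eqref{eq:alg}, we obtain
\[
Xu=v+f_1,\qquad Xv=\sq^{jk}\rd_j\rd_ku+f_2,\qquad\nrm{\nb f_1}_2+\nrm{f_2}_2\lesssim\nu\sigma .
\]
Here $f_1$ has frequencies $\lesssim\nu$. The terms in which $\dv u$ appears, or in which a derivative falls on $\widetilde M$, have been put into $f_1$ and $f_2$. The homogeneous system is the wave equation $X^2u=\sq^{jk}\rd_j\rd_ku$.

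Split $I$ into $O(\nu^q)$ intervals $I'$ with $\int_{I'}\sigma\le1$. Then $|I'|\le\int_{I'}\widetilde\ell\le\nu^{-q}$, and therefore
\[
|I'|\int_{I'}\rho^{-1}\widetilde\ell\le\nu^{1-3q}\le1 .
\]
So Theorem \ref{thm:T} applies on $I'$, and the first order terms of $X^2$ are harmless by Gronwall's inequality. We take $r=100$ and use Duhamel's formula for the system. Bernstein's inequality and H\"older's inequality in time give
\[
\nrm u_{L^2(I')L^\infty}\lesssim\nu^{3/100}\nu^{-2/100}\nu .
\]
It remains to square and sum over $I'$.
\end{proof}

\subsection{Null forms}\label{ss:null}
Let $M_0\in\mathbb M$ be constant, and put $C(\xi)=-J\xi\times M_0$. The range of $C(\xi)$ is the space $\{u:\xi\cdot u=0\}$. On this space $C(\xi)=\beta\cdot\xi-J\xi\times\sm$. By \eqref{eq:alg}, it is diagonalizable there, with the nonzero eigenvalues
\[
\tau_\pm(\xi)=\beta\cdot\xi\pm|\xi|_*,\qquad|\xi|_*^2=\xi\cdot\sq\xi .
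\]
Let $\Pi_\pm(\xi)$ and $\Pi_0(\xi)$ be the spectral projections of $C(\xi)$ for $\tau_\pm$ and $0$. They are smooth and homogeneous of degree $0$. Moreover $\Pi_-(\xi)=\Pi_+(-\xi)$, and $\Pi_0(\xi)u=0$ if $\xi\cdot u=0$. The space
\[
W_\omega=\{(u,M_0u):u\in\operatorname{ran}\Pi_+(\omega)\}
\]
consists of the amplitudes of plane waves with null covector $\zeta=(\tau_+(\omega),\omega)$.

\begin{definition}
A trilinear form $\cN$ on $\R^{12}$ is a \emph{null form} if it vanishes on $W_\omega\times W_\omega\times W_\omega$ for all $M_0\in\mathbb M$ and $\omega\ne0$.
\end{definition}

\begin{lemma}\label{lem:null}
Fix $j$, and let $b_\alpha=F_{j\alpha}[Z_1]$. Then
\[
\cN(Z_1,Z_2,Z_3)=\brk{V_3,\ b_0u_2+Jb_x\times V_2}
\]
is a null form.
\end{lemma}
\begin{proof}
Let $Z_i\in W_\omega$. Since $M_0$ and $Jb_x\times{}$ are symmetric, $\cN$ is symmetric in $Z_2,Z_3$. So we may take $Z_2=Z_3$. Then
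\[
\cN=b_0(E\cdot\cD+\cH\cdot B)+2b_x\cdot(E\times\cH).
\]
Up to a factor, this is $b_\alpha T^\alpha{}_0$, where $T$ is the energy-momentum tensor of $Z_2$ for the metric $g_0$ of $M_0$. By Maxwell's equations, $F[Z_i]=\zeta\wedge e_i$ with $g_0^{-1}(\zeta,e_i)=0$. Hence $T_{\alpha\beta}=g_0^{-1}(e_2,e_2)\zeta_\alpha\zeta_\beta$. On the other hand, $b$ is a linear combination of $\zeta$ and $e_1$, so $g_0^{-1}(b,\zeta)=0$.
\end{proof}

\subsection{The trilinear estimate}
\begin{proposition}\label{prop:tri}
Let $\cN$ be a null form, and let $Z_j$ have frequency $\nu_j$. Put $\mu=\min\nu_j$ and $\Lambda=\max\nu_j$. Then
\[
\Big|\int_I\!\int\cN(Z_1,Z_2,Z_3)\Big|\lesssim\log(2\Lambda)\big(\Lambda^{1/4}\mu^{0.71}+\Lambda^{2/5}\mu^{1/2}\big)\prod_j\nrm{Z_j}_{\cW_{\nu_j}}.
\]
\end{proposition}
\begin{proof}
By symmetry, we may assume that $\nu_1=\mu$ and $\nu_2\sim\nu_3\sim\Lambda$. In Steps 1 and 2, we fix a constant matrix $M_0$ in our compact set and a number $m$ with $1\le m\le c\mu$, where $c$ is small.

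\pfstep{Step 1: A multiplier estimate}
After a linear change of variables, $|\xi|_*=|\xi|$. Fix three signs. For $\xi_1+\xi_2+\xi_3=0$, put
\[
\rho_j=\pm_j|\xi_j|,\qquad\omega_j=\xi_j/\rho_j,\qquad\Omega=\rho_1+\rho_2+\rho_3 .
\]
From $\rho_3^2=|\rho_1\omega_1+\rho_2\omega_2|^2$ we get
\begin{equation}\label{eq:res}
\Omega\,(\rho_1+\rho_2-\rho_3)=\rho_1\rho_2|\omega_1-\omega_2|^2 .
\end{equation}
Let $n(\omega_1,\omega_2,\omega_3)$ be $\cN$ composed with the orthogonal projections onto the $W_{\omega_j}$. It is smooth, and it vanishes when $\omega_1=\omega_2=\omega_3$. Let $\mathcal T$ be the trilinear Fourier multiplier with symbol $n/(m+i\Omega)$, smoothly cut off to $|\xi_j|\sim\nu_j$. We claim that
\begin{align}
|\mathcal T(f_1,f_2,f_3)|&\lesssim(m\mu)^{-1/2}\nrm{f_1}_\infty\nrm{f_2}_2\nrm{f_3}_2,\label{eq:T1}\\
|\mathcal T(f_1,f_2,f_3)|&\lesssim\mu^{1/2}\log(2\mu)\nrm{f_1}_2\nrm{f_2}_2\nrm{f_3}_2 .\label{eq:T2}
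\end{align}

Let $\theta_0\sim(m/\mu)^{1/2}$ be dyadic. Decompose the symbol smoothly into the regions $|\omega_1-\omega_2|\sim\theta$, for dyadic $\theta\in(\theta_0,1]$, and the region $|\omega_1-\omega_2|\lesssim\theta=\theta_0$. Decompose further so that $\omega_1$ lies in a cap of radius $\theta$ with center $\omega$. On each piece use the coordinates
\[
\xi_1=\mu(a_1\omega+\theta y_1),\qquad\xi_2=\Lambda(a_2\omega+\theta y_2),\qquad y_j\perp\omega .
\]
These range over a bounded set. Call a function \emph{regular} if it and its derivatives in these coordinates are uniformly bounded. We show that each piece of the symbol is $(\mu\theta)^{-1}$ times a regular function.

If $\theta\sim1$, then $\mu/\Omega$ is regular by \eqref{eq:res}, and the assertion follows. Let $\theta\ll1$. Then $\xi_3=-\Lambda(a_3\omega+\theta y_3)$, where $a_3=a_2+\frac\mu\Lambda a_1$, $y_3=y_2+\frac\mu\Lambda y_1$ and $|a_3|\sim1$. Also $\rho_1+\rho_2=\Lambda(a_3+O(\theta^2))$. There are two cases.

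\pfstep{- Case 1: $\omega_3$ is near $\omega$}
Each $(\omega_j-\omega)/\theta$ is regular, and so $n/\theta$ is regular. Moreover $|\rho_1+\rho_2-\rho_3|\sim\Lambda$. By \eqref{eq:res}, $\Omega/(\mu\theta^2)$ is regular, and it is bounded away from zero if $\theta>\theta_0$. As $m\sim\mu\theta_0^2$, the assertion follows.

\pfstep{- Case 2: $\omega_3$ is near $-\omega$}
Now $\Omega/\Lambda$ is regular and bounded away from zero. So the symbol is $\Lambda^{-1}$ times a regular function, which is more than enough.

\smallskip
Each piece thus has a kernel of $L^1$ norm $O((\mu\theta)^{-1})$. On it, $\xi_2$ and $\xi_3$ make an angle $O(\theta)$ with the line $\R\omega$, so we can sum over $\omega$ by Cauchy-Schwarz and Plancherel. Summing over $\theta$ gives \eqref{eq:T1}. On each piece $\xi_1$ lies in a set of volume $O(\mu^3\theta^2)$. By Bernstein's inequality, we may replace $\nrm{f_1}_\infty$ there by $\mu^{3/2}\theta\nrm{f_1}_2$. This gives \eqref{eq:T2}.

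\pfstep{Step 2: Constant coefficients}
Let $\cL^0_\nu$ be the operator $\cL_\nu$ for $M_0$. Suppose that the $Z_j$ have compact support in time, and that
\[
\cL^0_{\nu_j}Z_j=f_j+f_j',\qquad|Z_j|+m^{-1}|f_j'|\le\sz_j\ \text{ pointwise}.
\]
We claim that
\begin{equation}\label{eq:const}
\begin{aligned}
\Big|\iint\cN(Z_1,Z_2,Z_3)\Big|\lesssim{}&\Big(\frac m\mu\Big)^{1/2}\int\nrm{\sz_1}_\infty\nrm{\sz_2}_2\nrm{\sz_3}_2\,dt\\
&+\mu^{1/2}\log(2\mu)\sum_j\int\nrm{f_j}_2\prod_{i\ne j}\nrm{\sz_i}_2\,dt .
\end{aligned}
\end{equation}
Write $Z_j=Z_j^++Z_j^-+Z_j^e$, where $Z_j^\pm=(\Pi_\pm u_j,M_0\Pi_\pm u_j)$. The remainder $Z_j^e$ is built from $\Pi_0u_j$ and $V_j-M_0u_j$. Therefore both $\nu_jZ_j^e$ and
\[
G_j^\pm:=(\rd_t-i\tau_\pm(-i\nb))Z_j^\pm
\]
are obtained from $f_j+f_j'$ by multipliers of order zero localized at frequency $\nu_j$. Such multipliers are bounded on $L^2$ and on $L^\infty$.

Consider first a term containing some $Z_j^e$, the other two factors being estimated by the $\sz_i$. The part $f_j'$ gives a factor $m/\nu_j\lesssim(m/\mu)^{1/2}$. The part $f_j$ gives a factor $\mu^{3/2}/\nu_j\le\mu^{1/2}$, after Bernstein's inequality in the first slot. Both are acceptable.

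There remain the terms with three half waves, whose signs we suppress. The Fourier transform of $Z_j$ then takes values in $W_{\omega_j}\otimes\mathbb C$. The three time frequencies add up to $\Omega$, because $\beta\cdot\sum\xi_j=0$. Integrating $\rd_t(\widehat Z_1\widehat Z_2\widehat Z_3)$ in time, we find
\begin{multline*}
\iint\cN(Z_1,Z_2,Z_3)=\int\big[m\mathcal T(Z_1,Z_2,Z_3)-\mathcal T(G_1,Z_2,Z_3)\\
-\mathcal T(Z_1,G_2,Z_3)-\mathcal T(Z_1,Z_2,G_3)\big]\,dt .
\end{multline*}
Apply \eqref{eq:T2} to the terms containing an $f_j$, and \eqref{eq:T1} to the others. This proves \eqref{eq:const}.

\pfstep{Step 3: Freezing the metric}
Normalize $\nrm{Z_j}_{\cW_{\nu_j}}=1$, and put $m_0=\Lambda^{1/2}$. Split $I$ into $O(m_0)$ intervals $I'$ with $\int_{I'}\ell\le1/m_0$. In particular $|I'|\le1/m_0$.

A Whitney decomposition of $I'$ towards its endpoints gives $1_{I'}=\chi_*+\sum\chi$, with the following properties. The function $\chi_*$ is bounded and is supported in a set of measure $O(1/\mu)$. There are $O(\log2\mu)$ functions $\chi$. Each is a bump function adapted to an interval of length $1/m$, where $m_0\le m\le c\mu$. The doubles $I''$ of these intervals lie in $I'$ and have bounded overlap.

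By H\"older's inequality, $\chi_*$ contributes $O(\mu^{-1/2}\nrm{Z_1}_{L^2(I')L^\infty})$. Now fix one $\chi$. Write $\chi=\chi_1\chi_2\chi_3$, with bump functions $\chi_j$ supported in $I''$. Choose a real Schwartz function $\varphi$ on $\R^3$ with compact Fourier support and $\int\varphi^3=1$. For $y\in\R^3$, put
\[
Z_j^y=\chi_j(t)\varphi(m(x-y))Z_j,\qquad M_y=\frac1{|I''|}\int_{I''}M(t,y)\,dt .
\]
The function $Z_j^y$ still has frequency $\nu_j$, and
\[
\iint\chi\,\cN(Z_1,Z_2,Z_3)=m^3\int\Big(\iint\cN(Z_1^y,Z_2^y,Z_3^y)\Big)dy .
\]
For $t\in I''$, we have
\[
\nu_j|M(t,x)-M_y|\lesssim\Lambda\brk{m(x-y)}\int_{I''}\ell\le m\brk{m(x-y)}.
\]
Derivatives of the cutoffs also cost a factor $m$. Hence Step 2 applies with $M_0=M_y$ and
\[
f_j=\chi_j\varphi(m(x-y))\cL_{\nu_j}Z_j,\qquad\sz_j=C\,1_{I''}\brk{m(x-y)}^{-5}|Z_j| .
\]
We integrate \eqref{eq:const} in $y$, using Cauchy-Schwarz on two of the $L^2$ factors. Since $|I''|\sim1/m$, the contribution of $\chi$ is at most a constant times
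\[
\mu^{-1/2}\nrm{Z_1}_{L^2(I')L^\infty}+\mu^{1/2}\log(2\mu)\sum_j\nrm{\cL_{\nu_j}Z_j}_{L^1(I'')L^2}.
\]
Summed over $\chi$ and $I'$, the second term gives $\mu^{1/2}\log(2\mu)\Lambda^{2/5}$. The first gives $\log(2\mu)\mu^{-1/2}m_0^{1/2}\nrm{Z_1}_{L^2L^\infty}$, and $\nrm{Z_1}_{L^2L^\infty}\lesssim\mu^{1.21}$ by Proposition \ref{prop:str}.
\end{proof}

\section{Proof of Theorem \ref{thm:uniq}: Uniqueness in the caloric-temporal gauge}\label{s:uniq}
Let $I=[0,T']$ and $\int_I\ell\le\epsilon\le1$. Implicit constants depend on $g$, on $K_1$ and on the cutoffs below, but not on $\epsilon$. Put
\[
d=\sup_{t\in I}\nrm{u-u'}_{\cB^{-\kappa}}<\infty .
\]
If $d=0$, then $F=F'$, and \eqref{eq:g2} gives $A=A'$. So suppose that $d>0$. By Lemma \ref{lem:para} and \eqref{eq:g2},
\begin{equation}\label{eq:dd}
\nrm{\delta F(t)}_{\cB^{-\kappa}}+\nrm{\delta\cR(t)}_{H^1}\lesssim\ell(t)^\kappa d .
\end{equation}
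Note that $\ell^\kappa$ is bounded in $L^2(I)$.

\subsection{The localized equations}
We treat the solutions and their difference together, by means of an index $k\in\{0,\kappa\}$. The pair $(A^{(0)},u^{(0)})$ stands for either $(A,u)$ or $(A',u')$, and
\[
(A^{(\kappa)},u^{(\kappa)})=d^{-1}(\delta A,\delta u).
\]
Fix a chart. Extend $M$ from a compact part of it to $\R^{1+3}$ as in Section \ref{s:waves}, by reflection in time and convex combination with the identity. For a smooth cutoff $\psi$ supported in that part, put
\[
z^{(k)}=\psi u^{(k)},\qquad Z^{(k)}=(z^{(k)},T_Mz^{(k)}),\qquad b^{(k)}=\psi A^{(k)}.
\]
All estimates below are proved for every such $\psi$. By \eqref{eq:para1}, $\nrm{Z_\nu^{(k)}}_{L^\infty L^2}\lesssim\nu^k$.

The form of the principal symbol of $\Gamma$ shows that
\[
\psi(\Gamma F)_\alpha=\sum_j\Gamma^j(\psi F_{j\alpha})+(\text{an operator of order }-2)F,
\]
with \emph{scalar} operators $\Gamma^j$ of order $-1$ on $\R^3$. Put $S^j_\nu=\nu P_\nu\Gamma^j\widetilde P_\nu$, to which Lemma \ref{lem:inv} applies. Then
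\begin{equation}\label{eq:b}
P_\nu b^{(k)}_\alpha=\nu^{-1}\sum_jF_{j\alpha}\big[S^j_\nu Z^{(k)}\big]+r_{\nu,\alpha},\qquad\nrm{r_\nu(t)}_2\lesssim\ell(t)^\kappa\nu^{k-1-\kappa}.
\end{equation}
The remainder $r_\nu$ has frequency $\nu$. It collects the contributions of $\cR$, of the lower order operators, and of $Mz-T_Mz$. We have bounded these by \eqref{eq:g1}, \eqref{eq:dd}, and \eqref{eq:para2} with $\vartheta=\kappa$. In particular,
\begin{equation}\label{eq:b2}
\nrm{b^{(k)}(t)}_{\cB^{1-k}}\lesssim\ell(t)^\kappa .
\end{equation}

Now multiply \eqref{eq:sys} by $\psi$. Writing $Z^{(k)}=(z,W)$, we obtain
\begin{equation}\label{eq:loc}
\rd_tz+J\curl W=-\sum\cQ(b^{(k_1)},Z^{(k_2)})+e,\qquad\dv z=\sum\cO(b^{(k_1)},Z^{(k_2)})+e' .
\end{equation}
The sums are over $k_1,k_2\in\{0,\kappa\}$ with $k_1+k_2=k$. The potentials $b$ are formed with a larger cutoff, equal to $1$ on the support of $\psi$. The errors obey
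\begin{equation}\label{eq:e}
\nrm{e(t)}_{\cB^{-k}}+\nrm{e'(t)}_{\cB^{-k}}\lesssim\ell(t).
\end{equation}
Indeed, they are of three kinds.
\begin{itemize}
\item Terms containing $\nb\psi$ are $O(\ell^\kappa)$, by Lemma \ref{lem:para}.
\item The term $\curl(Mz-T_Mz)$ is $O(\ell)$, by \eqref{eq:para2} with $\vartheta=1$.
\item The products of $b^{(k_1)}$ with $Mz^{(k_2)}-T_Mz^{(k_2)}$ are $O(\ell^{\kappa+1/2})$, by \eqref{eq:prod}, \eqref{eq:b2}, and \eqref{eq:para2} with $\vartheta=1/2$.
\end{itemize}

\subsection{Space-time estimates}
\begin{lemma}\label{lem:waves}
We have $\nrm{Z^{(k)}_\lambda}_{\cW_\lambda}\lesssim\lambda^k$ and $\nrm{Z_\lambda^{(k)}}_{L^2L^\infty}\lesssim\lambda^{k+1.21}$.
\end{lemma}
\begin{proof}
By \eqref{eq:loc}, \eqref{eq:e} and \eqref{eq:para1},
\[
\nrm{\cL_\lambda Z^{(k)}_\lambda}_{L^1L^2}\lesssim\lambda^k+\sum\nrm{P_\lambda\cO(b^{(k_1)},Z^{(k_2)})}_{L^1L^2}.
\]
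By \eqref{eq:prod} and \eqref{eq:b2},
\begin{equation}\label{eq:crude}
\nrm{P_\lambda\cO(b^{(k_1)},Z^{(k_2)})}_2\lesssim\ell^\kappa\lambda^{k+1/2}.
\end{equation}
So Proposition \ref{prop:str} applies with $q=1/2$. Together with \eqref{eq:b} and Bernstein's inequality for $r_\nu$, it gives
\[
\nrm{Z^{(k)}_\nu}_{L^2L^\infty}\lesssim\nu^{k+1.26},\qquad\nrm{b^{(k)}_\nu}_{L^2L^\infty}\lesssim\nu^{k+0.26}.
\]
We now estimate the products again. If one factor has frequency $\ll\lambda$, put it in $L^2L^\infty$ and the other in $L^2L^2$. This gives $\lambda^{k+0.26}$. If both have frequency $\sim\nu\gtrsim\lambda$, we may either do the same or use Bernstein's inequality from $L^1_x$. This gives
\[
\sum_{\nu\gtrsim\lambda}\min\big(\nu^{k+0.26},\lambda^{3/2}\nu^{k-1}\big)\lesssim\lambda^{1.5(k+0.26)/1.26}\le\lambda^{k+2/5},
\]
where the last inequality holds because $k\le0.45$. The first bound follows. The second is then Proposition \ref{prop:str} with $q=2/5$.
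\end{proof}

\subsection{The energy estimate}
From now on $Z=(z,W)$ denotes $Z^{(\kappa)}$, and $\brk{\cdot,\cdot}$ is the inner product of $L^2_x$. We shall prove that
\begin{equation}\label{eq:goal}
\lambda^{-2\kappa}\nrm{z_\lambda(t)}_2^2\lesssim\epsilon^{1/50}\qquad(t\in I).
\end{equation}
Summing over a partition of unity and recalling the definition of $d$, we then get $1\lesssim\epsilon^{1/50}$. This is absurd for small $\epsilon$, so \eqref{eq:goal} proves the theorem.

\pfstep{Step 1: Reduction to trilinear terms}
We differentiate $\frac12\brk{Mz_\lambda,z_\lambda}$, which vanishes at $t=0$, using \eqref{eq:loc}. The terms containing $\rd_tM$ or $e$ are $O(\ell\lambda^{2\kappa})$. In the others we replace $Mz_\lambda$ by $W_\lambda$. By \eqref{eq:para1} and \eqref{eq:crude}, this costs
\[
\lambda^\kappa\min(1,\ell/\lambda)\big(\lambda^{1+\kappa}+\ell^\kappa\lambda^{\kappa+1/2}\big)\lesssim\ell\lambda^{2\kappa}.
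\]
Since $J\curl$ is skew-adjoint, we are left with
\begin{equation}\label{eq:left}
\lambda^{-2\kappa}\int_0^t\brk{W_\lambda,P_\lambda\cQ(b^{(k_1)}_{\nu_1},Z^{(k_2)}_{\nu_2})}\,dt',
\end{equation}
summed over $\nu_1,\nu_2$ and over $(k_1,k_2)=(0,\kappa),(\kappa,0)$.

Let $\mu$ and $\Lambda$ be the smallest and the largest of $\nu_1,\nu_2,\lambda$. The two larger frequencies are comparable. By Lemma \ref{lem:waves} and \eqref{eq:b}, the natural size of the three factors, including $\lambda^{-2\kappa}$, is
\[
w=\lambda^{-\kappa}\nu_1^{k_1-1}\nu_2^{k_2}.
\]
If $\mu=\lambda$, then $w\sim\mu^{-1}(\mu/\Lambda)^{1-\kappa}$. If $\mu=\nu_2$, then $w\lesssim\Lambda^{-1}$. If $\mu=\nu_1$ and $k_1=\kappa$, then $w\sim\mu^{-1}(\mu/\Lambda)^\kappa$. Thus
\begin{equation}\label{eq:w}
w\lesssim\mu^{-1}(\mu/\Lambda)^\kappa,
\end{equation}
except when $k_1=0$ and $\nu_1\ll\lambda$.

\pfstep{Step 2: The exceptional terms}
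Let $k_1=0$, and let $b$ be the sum of the $b^{(0)}_{\nu_1}$ with $\nu_1\ll\lambda$. By bi-invariance of the inner product,
\[
\brk{W_\lambda,J[b_x\times W_\lambda]}=0,\qquad\brk{Mz_\lambda,[b_0,z_\lambda]}=0 .
\]
As $\nrm b_\infty\lesssim\lambda^{1/2}$, it follows from \eqref{eq:para1} that $\brk{W_\lambda,\cQ(b,Z_\lambda)}=O(\ell\lambda^{2\kappa})$.

We may therefore replace $P_\lambda\cQ(b,Z)$ by the commutator $P_\lambda\cQ(b,Z)-\cQ(b,Z_\lambda)$. If $\lambda^3\phi(\lambda x)$ is the kernel of $P_\lambda$, this commutator equals
\[
-\int\!\!\int_0^1\phi(y)\,y^l\,\cQ\big(\lambda^{-1}\rd_lb(x-\vartheta y/\lambda),\ \widetilde P_\lambda Z(x-y/\lambda)\big)\,d\vartheta\,dy .
\]
By Lemma \ref{lem:inv}, the translations cost only powers of $\brk y$, which $\phi$ absorbs. The operator $\lambda^{-1}\rd_l$ preserves the form \eqref{eq:b} and gains a factor $\nu_1/\lambda$. So these terms are averages of terms like \eqref{eq:left} with $w\sim\Lambda^{-1}$. Hence \eqref{eq:w} holds for them too.

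\pfstep{Step 3: Estimates for the dyadic terms}
We insert \eqref{eq:b} for $b_{\nu_1}$ and distinguish three cases.

\pfstep{- Case 1: The main part of $b_{\nu_1}$}
Expanded in a basis of $\mathfrak g$, the integrand is a finite sum of the null forms of Lemma \ref{lem:null}. By Proposition \ref{prop:tri}, Lemmas \ref{lem:inv} and \ref{lem:waves}, and \eqref{eq:w}, its contribution is at most a constant times
\[
\log(2\Lambda)\big(\mu^{0.16}\Lambda^{-0.2}+\mu^{-0.05}\Lambda^{-0.05}\big)\lesssim\Lambda^{-0.03}.
\]

\pfstep{- Case 2: The remainder $r_{\nu_1}$, with $\nu_1>\mu$}
Here $\nu_1\sim\Lambda$. Put $r_{\nu_1}$ in $L^2L^2$, the factor of frequency $\mu$ in $L^2L^\infty$, and the third factor in $L^\infty L^2$. We obtain $w\Lambda^{-\kappa}\mu^{1.21}\lesssim\Lambda^{-0.24}$.

\pfstep{- Case 3: The remainder $r_{\nu_1}$, with $\nu_1=\mu$}
We may either apply Bernstein's inequality to $r_{\nu_1}$, or put one of the other factors in $L^2L^\infty$. We obtain
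\[
w\mu^{-\kappa}\min(\mu^{3/2},\Lambda^{1.21})\le w\mu^{1-\kappa}\Lambda^{1.21/3}\lesssim\Lambda^{-0.04}.
\]

\pfstep{Step 4: Completion of the proof}
Each dyadic term is thus $O(\Lambda^{-0.03})$. By Bernstein's inequality and \eqref{eq:b2}, it is also $O(w\mu^{3/2}\int_I\ell)=O(\epsilon\Lambda^{1/2})$. Interpolating, it is $O(\epsilon^{1/50}\Lambda^{-1/60})$. For given $\lambda$ and $\Lambda$ there are $O(\log2\Lambda)$ terms, so their sum is $O(\epsilon^{1/50})$. The errors of size $\ell\lambda^{2\kappa}$ contribute $O(\epsilon)$. This proves \eqref{eq:goal}. \qed

\appendix
\section{Approximation of initial data}\label{s:app}
\begin{proof}[Proof of Lemma \ref{lem:approx}]
Using $\gamma$, we view $\overline\cD$ as a 1-form, so that \eqref{eq:constraint} reads $d_{\overline A}^*\overline\cD=0$. As in \cite{KM,O1}, we restore the constraint by solving a covariant Laplace equation. On a closed manifold this requires care, since $d_{\overline A}$ may have a kernel. We use the heat flow to smooth $\overline A$ without losing that kernel.

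Let $A(s)$ be the DeTurck flow of $\overline A$, and put $A_s=\nb^jA_j$, so that $F_{sj}=\D^kF_{kj}$. Given $\phi_0\in H^1$ with $d_{\overline A}\phi_0=0$, solve $\D_s\phi=\D^j\D_j\phi$ with data $\phi_0$. This equation reads
\[
\rd_s\phi=\nb^j\nb_j\phi+2[A^j,\nb_j\phi]+[A^j,[A_j,\phi]] .
\]
Since $\nrm{A(s)}_\infty\lesssim s^{-1/4}$, it has a solution in $C_sH^1$ which is smooth for $s>0$. The 1-form $\eta_j=\D_j\phi$ lies in $C_sL^2$ and vanishes at $s=0$. It obeys
\[
(\D_s-\D^k\D_k)\eta_j=[F_{sj}-\D^kF_{kj},\phi]+\cO(F,\eta)+\cO(\eta),
\]
and the first term on the right is zero. As $\nrm{F(s)}_\infty\lesssim s^{-3/4}$ is integrable, Gronwall's inequality gives $\eta=0$. The map $\phi_0\mapsto\phi(s)$ is injective on the finite dimensional space $\ker d_{\overline A}$ for small $s$. Hence $\dim\ker d_{A(s)}\ge\dim\ker d_{\overline A}$.

Put $A^n=A(s_n)$ with $s_n\to0$, and $\Delta_n=d_{A^n}^*d_{A^n}$. Since $A^n\to\overline A$ in $H^1$, the eigenvalues of $\Delta_n$ converge to those of $d_{\overline A}^*d_{\overline A}$. By the inequality just proved, the first nonzero eigenvalue of $\Delta_n$ stays bounded away from zero.

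Now take smooth $\widetilde\cD^n\to\overline\cD$ in $L^2$, and solve $\Delta_n\phi_n=d_{A^n}^*\widetilde\cD^n$ with $\phi_n\perp\ker d_{A^n}$. The right side tends to zero in $H^{-1}$, so $\phi_n\to0$ in $H^1$. The smooth pairs $(A^n,\widetilde\cD^n-d_{A^n}\phi_n)$ satisfy \eqref{eq:constraint} and converge to $(\overline A,\overline\cD)$.
\end{proof}

\end{document}
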